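\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title[Explicit bounds for moments of the zeta function]{Explicit conditional bounds for moments of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\QED}{\begin{flushright}Q.E.D.\end{flushright}}

\begin{document}

\begin{abstract}
Harper proved, on the Riemann Hypothesis, that $\int_T^{2T}|\zeta(1/2+it)|^{2k}dt\ll_k T\log^{k^2}T$. Under the same hypothesis we show, for every fixed $k>0$, that the constant may be taken to be the conjectured arithmetic factor times an explicit integral. As a consequence, the sixth moment is asymptotically at most $22$ times its conjectured value, and the fifth moment at most $3.7$ times.

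The proof uses no exceptional sets. We lengthen a smoothed Euler product continuously, and obtain a differential inequality for its mean square from the positivity of Weil's quadratic form.
\end{abstract}

\maketitle

\section{Introduction}
Our purpose is to put an explicit constant into the upper bound for
$$M_k(T):=\int_T^{2T}|\zeta(1/2+it)|^{2k}\,dt .$$
Keating and Snaith~\cite{KS} conjectured that $M_k(T)\sim a(k)f(k)T\log^{k^2}T$, with
$$a(k):=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{j\ge0}\frac{d_k(p^j)^2}{p^j},\qquad f(k):=\frac{G(k+1)^2}{G(2k+1)} .$$
Here $d_k(n)$ are the Dirichlet coefficients of $\zeta^k$, and $G$ is the Barnes function.

Our constant depends on a \emph{profile}, meaning a function $\kappa:\R\to[0,\infty)$ of bounded variation, supported on $[0,1]$, with $\int\kappa=\sqrt2$. Given a profile and $k>0$, put
$$h(u):=\int_\R\kappa(x)\kappa(x+u)\,dx,\qquad c:=h(0),\qquad w(u):=\int_u^\infty h(x)\,dx\quad(u\ge0),$$
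so that $w$ decreases from $w(0)=1$ to $w(1)=0$. For $v\ge0$ put
$$g_1(v):=\kappa(v)^2,\qquad g_2(v):=\kappa(v)\int_0^v w(u)\kappa(v-u)\,du,$$
$$r_k(v):=2g_2(v)+k\int_0^v\big(2cg_2(u)-g_1(u)\big)\,du .$$
Lastly, with $\gamma_0$ denoting Euler's constant, put
$$S(y):=\exp\Big(\gamma_0+\int_0^1\frac{w(u)^2e^{yu}-1}{u}\,du\Big),\qquad R_k(y):=\int_0^1r_k(v)e^{yv}\,dv .$$

\begin{thm}
Suppose that the Riemann Hypothesis holds, and fix $k>0$ and a profile $\kappa$. Then $M_k(T)\le\big(C_\kappa(k)+o(1)\big)\,a(k)\,T\log^{k^2}T$ as $T\to\infty$, where
\begin{equation}\label{const}
C_\kappa(k):=\frac1{\Gamma(k^2)}\int_0^\infty z^{k^2-1}S(kc-z)^{k^2}R_k(kc-z)\,dz<\infty .
\end{equation}
\end{thm}

A parabolic profile gives the following numerical bounds. Recall that $f(3)=42/9!$.

\begin{thm}
Suppose that the Riemann Hypothesis holds. For all large $T$,
$$\int_T^{2T}|\zeta(1/2+it)|^6\,dt\le22\cdot\frac{42}{9!}\,a(3)\,T\log^9T$$
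and
$$\int_T^{2T}|\zeta(1/2+it)|^5\,dt\le3.7\,f(5/2)\,a(5/2)\,T\log^{25/4}T .$$
\end{thm}

The conditional estimate $M_k(T)\ll_kT\log^{k^2}T$ for all $k\ge0$ is due to Harper~\cite{Harper}, who removed a factor $\log^\epsilon T$ from a bound of Soundararajan~\cite{Sound}. Radziwi\l\l~\cite{Rad} had earlier treated $k<2+2/11$, and for $k\le2$ the estimate is now unconditional by work of Heap, Radziwi\l\l{} and Soundararajan~\cite{HRS}. Harper's constant has the shape $\exp(e^{O(k)})$, as does the one in the recent proof of Arguin, Bailey and Roberts~\cite{ABR}. Tingyu Tao~\cite{Tao} optimised Harper's argument and reached $O(\exp(e^{18.63k}))$. At $k=3$ the number $\exp(e^{18.63k})$ has more than $10^{23}$ digits.

The closest predecessor of Theorem 1 is a result of Heath-Brown~\cite{HB}, who showed on the Riemann Hypothesis that
\begin{equation}\label{hb}
M_k(T)\le\Big(\frac{2}{(2-k)\Gamma(k^2+2)}+o(1)\Big)a(k)T\log^{k^2}T\qquad(0<k<2).
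\end{equation}
We explain in \S6 that this constant is the value of \eqref{const} for an exponential $\kappa$, so Theorem 1 can be viewed as carrying \eqref{hb} past its pole at $k=2$. Numerical \emph{lower} bounds for the sixth moment have been studied for a long time: see \cite{CG,SoundMean}, and \cite{DP,sixth} for recent work. We know of no earlier numerical upper bound of the correct order.

\vspace{12pt}
We now describe the argument informally. Soundararajan's starting point was that, on the Riemann Hypothesis, $|\zeta|$ is majorised by a smoothed Euler product. In our notation, and roughly speaking,
\begin{equation}\label{heur}
|\zeta(1/2+it)|^{2k}\le T^{kc/\ell}|F_\ell(1/2+it)|^2,\qquad F_\ell(s)\approx\exp\Big(k\sum_{p\le e^\ell}\frac{w(\log p/\ell)}{p^s}\Big).
\end{equation}
One wants $\ell\asymp\log T$, but then the Dirichlet series for $F_\ell$ is too long for its mean square to be computed. Harper lets $\ell$ depend on $t$, according to the first block of primes whose contribution is unusually large. We also use all scales $\ell$, but we link them through two observations.
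\begin{enumerate}
\item Since $-w'=h$ is positive definite, the majorant in \eqref{heur} \emph{decreases} with $\ell$ at every point $t$. For $\ell<\log2$ the product is empty and the mean square is known. An upper bound for the moment will therefore follow from a lower bound for the average rate of decrease.
\item That rate is $|F_\ell|^2$ times a non-negative sum over zeros. We can bound it from below by subtracting a Dirichlet polynomial from $F_\ell$ and discarding a square. This is the device behind the lower bounds for moments of Conrey and Ghosh~\cite{CG}, and we apply it inside Weil's quadratic form~\cite{Weil}.
\end{enumerate}

The majorant starts out as large as a power of $T$, so the lower bound has to be very accurate. It agrees with the prediction of the random Euler product model, except for a tail involving $e^\ell$-smooth integers larger than about $Te^{-\ell}$. That tail decays faster than any exponential in $(\log T)/\ell$, and so beats the factor $T^{kc/\ell}$ whatever the value of $k$. Integrating it over $\ell$ produces \eqref{const}.

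Theorem 1 is proved in \S\S2--4, without using any earlier moment bound, and Theorem 2 is proved in \S5. In \S6 we discuss how far these results remain from the conjecture.

\section{Some tools}
Throughout, $T$ is large, $s=\sigma+it$, and
$$L:=\log T,\qquad N:=T/L^2 .$$
We shall use Euler products of length an arbitrarily large power of $T$, and so must remove the effect of the pole of $\zeta$. For this we work with the signed measure
$$d\nu(v):=\sum_{q\ge2}\Lambda(q)\,\delta_{\log q}-\mathbf 1_{v>L}\,e^v\,dv .$$

The first tool is a quantitative form of Weil's positivity.

\begin{prop}
Suppose that the Riemann Hypothesis holds. Let $\Phi:\R\to\C$ be continuous, compactly supported and positive definite, and suppose that the distribution $\Phi''$ is a measure of total variation at most $V$. Then for $T/2\le t\le3T$,
$$2\Re\int\Phi(v)e^{-v(1/2+it)}\,d\nu(v)\le\Big(L-\frac1{10}\Big)\Phi(0)+O(V/T),$$
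with an absolute implicit constant.
\end{prop}

To see this, write $\hat\Phi(u)=\int\Phi(v)e^{iuv}dv$. We have $0\le\hat\Phi(u)\le V/u^2$ for real $u$, as well as $\int\hat\Phi=2\pi\Phi(0)$ and $|\Phi|\le\Phi(0)$. The Guinand--Weil formula (see \cite[Lemma 1]{GG}) states that
\begin{multline*}
2\Re\sum_q\frac{\Lambda(q)\Phi(\log q)}{q^{1/2+it}}=-\sum_\gamma\hat\Phi(\gamma-t)+2\Re\int_\R\Phi(v)e^{v(1/2-it)}dv\\
+\frac1{2\pi}\int_\R\hat\Phi(u-t)\Big(\Re\frac{\Gamma'}{\Gamma}\Big(\frac14+\frac{iu}2\Big)-\log\pi\Big)du,
\end{multline*}
where $1/2+i\gamma$ runs over the non-trivial zeros. Each $\gamma$ is real, so $\hat\Phi(\gamma-t)\ge0$. In the first integral, the range $v>L$ is accounted for by the continuous part of $\nu$. The range $v\le L$ contributes $O(\Phi(0)T^{-1/2}+VT^{-3/2})$, after two integrations by parts. By Stirling's formula the bracket in the last integral is at most $L-1/5$ for $|u|\le5T$, and at most $L-1/5+\log(|u|/T)$ otherwise. Hence the last term is at most $(L-1/5)\Phi(0)+O(V/T)$, and the proposition follows.

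\vspace{12pt}
The second tool is a mean value formula with a very small error. Let $H:=T/L$. Let $W$ be the convolution of the uniform probability density on $[T-T/\sqrt L,\,2T+T/\sqrt L]$ with the centred Gaussian density of variance $H^2$. Then $W$ is entire, and $W(t)\ge(1-o(1))/T$ on $[T,2T]$. We write
$$\langle X\rangle:=\int_{T/2}^{3T}X(t)W(t)\,dt,\qquad\mathcal X:=\{\log n:n\ge1\}\cup[L,\infty).$$
The set $\mathcal X$ is closed under addition and contains the support of $\nu$.

\begin{prop}
Fix $B>0$. Let $X(s)$ be entire, with $|X(s)|\le T^B$ for $1/2\le\sigma\le2$ and $T/2\le t\le3T$. Suppose that $X(s)=\int e^{-sx}d\lambda(x)$ on the line $\sigma=2$, where $\lambda$ is a measure on $\mathcal X$ with $\int e^{-2x}|d\lambda(x)|\le T^B$. Then for all positive integers $n\le N$,
$$\big\langle X(1/2+it)\,n^{it}\big\rangle=\frac{\lambda(\{\log n\})}{\sqrt n}+O_B\big(e^{-L^2/10}\big).$$
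\end{prop}

Indeed, we can move the integral of $X(s)n^{s-1/2}W(-i(s-1/2))$ to the line $\sigma=2$, and then extend it to the whole line. By the Gaussian decay of $W$ this costs $O(T^{O(1)}e^{-L^2/9})$. Fubini's theorem, and a shift back in the inner integral, leave us with
$$\int e^{-x/2}\Big(\int_\R W(t)e^{it(\log n-x)}dt\Big)d\lambda(x).$$
The point $x=\log n$ gives the main term. Any other $x\in\mathcal X$ has $d:=|x-\log n|\ge1/(2N)$, and there the integrand has modulus at most
$$e^{-x/2-H^2d^2/2}\le e^{-2x}N^{3/2}e^{3d/2-H^2d^2/2}\ll e^{-2x}T^{3/2}e^{-L^2/8}.$$
This proves Proposition 2.

\section{Outline of the proof of Theorem 1}
Here we fix notation and reduce Theorem 1 to three lemmas, whose proofs occupy \S4. The Riemann Hypothesis is assumed from now on. We put $m:=k^2$ and fix $0<\tau_0\le1$, which will tend to zero at the very end. Implicit constants may depend on $k$, $\kappa$ and $\tau_0$.

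For $\ell\ge1/2$ define the entire functions
$$D_\ell(s):=\int\frac{w(v/\ell)}{v}e^{-sv}\,d\nu(v),\qquad F_\ell(s):=\exp(kD_\ell(s)).$$
Thus $F_{1/2}=1$. When no argument is shown, $F_\ell$ is evaluated at $1/2+it$. Define a multiplicative function $b=b_\ell\ge0$, and two sums attached to it, by
$$\sum_n\frac{b(n)}{n^s}=\exp\Big(k\sum_{q\ge2}\frac{\Lambda(q)w(\log q/\ell)}{q^s\log q}\Big),$$
$$J(\ell):=\sum_n\frac{b(n)^2}n,\qquad E(\ell):=\sum_{n>Ne^{-\ell}}\frac{b(n)^2}n .$$

Weil's form at height $t$ will appear in the shape
$$Q_t(\phi):=L\int|\phi(y)|^2dy-2\Re\int e^{-v(1/2+it)}\int\phi(y+v)\overline{\phi(y)}\,dy\,d\nu(v).$$
We put $\kappa_\ell(y):=\ell^{-1/2}\kappa(y/\ell)$, so that $\int\kappa_\ell(y+v)\kappa_\ell(y)dy=h(v/\ell)$. Finally, let
\begin{multline*}
K^-(\ell):=L\int\kappa_\ell(y)^2\sum_{n\le Ne^{-y}}\frac{b(n)^2}{n}\,dy\\
-2\sum_q\Lambda(q)\int\kappa_\ell(y)\kappa_\ell(y-\log q)\sum_{n\le Ne^{-y}}\frac{b(n)b(nq)}{nq}\,dy,
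\end{multline*}
and let $K^+(\ell)$ be the same expression with both inner sums taken over $n>Ne^{-y}$.

\begin{lem}
Uniformly for $\ell\ge1/2$, $1/2\le\sigma\le2$ and $T/2\le t\le3T$, we have
$$|F_\ell(s)|\le T^{kc}\qquad\text{and}\qquad|\zeta(s)|^{2k}\le\big(1+O(T^{-1/2})\big)e^{kcL/\ell}|F_\ell(s)|^2 .$$
\end{lem}

\begin{lem}
Uniformly for $1/2\le\ell\le L/\tau_0$, we have
$$\big\langle|F_\ell|^2Q_t(\kappa_\ell)\big\rangle\ge K^-(\ell)-E(\ell)-O\big(e^{-L^2/11}\big).$$
\end{lem}

\begin{lem}
There is a positive measure $\mu$ on $[0,\infty)$ with $\int e^{yx}d\mu(x)=S(y)^m$ for all real $y$. Put $U_j(\tau):=\int_\tau^\infty(\mu*g_j)(x)\,dx$ for $j=1,2$. If $\tau>0$ is fixed, $\ell=L/\tau$ and $T\to\infty$, then
$$\frac{J(\ell)}{\ell^m}\to a(k)S(0)^m,\qquad\frac{K^+(\ell)}{L\ell^m}\to a(k)\Big(U_1(\tau)-\frac{2k}\tau U_2(\tau)\Big).$$
Moreover, for any fixed $B>0$, and uniformly for $1/2\le\ell\le L/\tau_0$,
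$$|K^+(\ell)|/L+E(\ell)\ll_B\ell^me^{-BL/\ell}.$$
\end{lem}

Let us deduce the theorem. Since $w'=-h$,
\begin{equation}\label{deriv}
\frac{\partial}{\partial\ell}D_\ell(s)=\frac1{\ell^2}\int h(v/\ell)e^{-sv}\,d\nu(v),
\end{equation}
and consequently
$$\frac{d}{d\ell}\Big(e^{kcL/\ell}\langle|F_\ell|^2\rangle\Big)=-\frac k{\ell^2}e^{kcL/\ell}\big\langle|F_\ell|^2Q_t(\kappa_\ell)\big\rangle .$$
In the same way $\partial b(n)/\partial\ell=k\ell^{-2}\sum_{q\mid n}\Lambda(q)h(\log q/\ell)b(n/q)$, which gives
$$\frac{d}{d\ell}\Big(e^{kcL/\ell}J(\ell)\Big)=-\frac k{\ell^2}e^{kcL/\ell}\big(K^-(\ell)+K^+(\ell)\big).$$
(Termwise differentiation is legitimate, because $b\le d_k$ and $b$ is supported on $e^\ell$-smooth numbers.) We subtract these identities and apply Lemma 2. The terms $K^-(\ell)$ cancel, and we obtain the differential inequality
\begin{equation}\label{key}
\frac{d}{d\ell}\Big(e^{kcL/\ell}\big(\langle|F_\ell|^2\rangle-J(\ell)\big)\Big)\le\frac k{\ell^2}e^{kcL/\ell}\Big(K^+(\ell)+E(\ell)+O\big(e^{-L^2/11}\big)\Big).
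\end{equation}

At $\ell=1/2$ we have $\langle|F_\ell|^2\rangle\le1=J(\ell)$. Integrate \eqref{key} from there to $\ell=L/\tau_0$, and substitute $\tau=L/\ell$, so that $d\ell/\ell^2$ becomes $d\tau/L$. The $O$-term contributes $o(1)$, since $e^{kcL/\ell}\le T^{2kc}$. Lemma 3 with $B=kc+1$ shows that $E(\ell)$ contributes $O(L^{m-1})$, and allows us to apply dominated convergence to $K^+(\ell)$. By Lemma 1 we also have $M_k(T)\le(1+o(1))Te^{kc\tau_0}\langle|F_{L/\tau_0}|^2\rangle$. Therefore
\begin{equation}\label{tau0}
\limsup_{T\to\infty}\frac{M_k(T)}{a(k)TL^m}\le\frac{e^{kc\tau_0}S(0)^m}{\tau_0^m}+\int_{\tau_0}^\infty\frac{e^{kc\tau}}{\tau^m}\Big(kU_1(\tau)-\frac{2m}\tau U_2(\tau)\Big)d\tau .
\end{equation}

It remains to let $\tau_0\to0$. Note that $U_1$ and $U_2$ decay faster than any exponential. We insert
$$\frac1{\tau^m}=\frac1{\Gamma(m)}\int_0^\infty z^{m-1}e^{-z\tau}dz,\qquad\frac m{\tau^{m+1}}=\frac1{\Gamma(m)}\int_0^\infty z^me^{-z\tau}dz .$$
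The right side of \eqref{tau0} becomes $\Gamma(m)^{-1}\int_0^\infty z^{m-1}I(z,\tau_0)\,dz$, where
$$I(z,\tau_0):=e^{y\tau_0}S(0)^m+\int_{\tau_0}^\infty e^{y\tau}\big(kU_1(\tau)-2zU_2(\tau)\big)d\tau,\qquad y:=kc-z .$$
Now $\int g_1=c$ and $\int g_2=\int_0^1wh=1/2$, so $kU_1(0)-2zU_2(0)=yS(0)^m$. Writing $V_j:=U_j(0)-U_j\ge0$, we find for $y<0$ that
$$I(z,\tau_0)=\int_{\tau_0}^\infty e^{y\tau}\big(2zV_2(\tau)-kV_1(\tau)\big)d\tau .$$
With $G_j(y):=\int_0^1g_j(v)e^{yv}dv$, we have $\int_0^\infty e^{y\tau}V_j(\tau)d\tau=S(y)^mG_j(y)/|y|$ for such $y$. Here $G_1(y)\ll|y|^{-1}$, and $G_2(y)\ll|y|^{-2}$ because $g_2(v)\ll v$. Also $S(y)\le1/|y|$, in view of the standard identity
\begin{equation}\label{expint}
\gamma_0+\int_0^1\frac{e^{-xu}-1}u\,du=-\log x-\int_1^\infty\frac{e^{-xu}}u\,du\qquad(x>0).
\end{equation}
It follows that $I(z,\tau_0)\ll(1+z)^{-m-2}$ for all $z>0$, uniformly in $0\le\tau_0\le1$. We may therefore let $\tau_0\to0$ under the integral over $z$. For $y<0$,
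$$I(z,0)=S(y)^m\Big(2G_2(y)+\frac{k\big(2cG_2(y)-G_1(y)\big)}{-y}\Big)=S(y)^mR_k(y),$$
the last step being an integration by parts that uses $\int(2cg_2-g_1)=0$. Both $I(z,0)$ and $S(y)^mR_k(y)$ are entire in $z$, so they agree everywhere. This gives \eqref{const}.
\QED

\section{Proofs of the Lemmas}

\subsection{Proof of Lemma 1}
The function $\Phi(v)=h(v/\ell)e^{-(\sigma-1/2)|v|}$ is positive definite, being a product of positive definite functions. The measure $h''$ has total variation at most $\Var(\kappa)^2$, so Proposition 1 applies with $\Phi(0)=c$ and $V\ll1$, uniformly in $\ell$ and $\sigma$. For large $T$ it follows from \eqref{deriv} that $2\Re\,\partial D_\ell(s)/\partial\ell\le cL/\ell^2$. In other words,
\begin{equation}\label{mono}
2\Re D_\ell(s)+cL/\ell\quad\text{is a non-increasing function of }\ell\ge1/2 .
\end{equation}
Its value at $\ell=1/2$ is $2cL$, which gives the first claim.

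For the second claim, suppose at first that $\sigma>1/2$. On the Riemann Hypothesis $\sum_{q\le x}\Lambda(q)=x+O(\sqrt x\log^2x)$, so $D_\infty(s):=\int_0^\infty e^{-sv}v^{-1}d\nu(v)$ converges and is analytic in this half-plane. Also
$$D_\ell(s)=\int_0^1h(u)\int_0^{u\ell}\frac{e^{-sv}}v\,d\nu(v)\,du\longrightarrow D_\infty(s)\qquad(\ell\to\infty).$$
For $\sigma>1$ we have
$$D_\infty(s)=\log\zeta(s)-\int_L^\infty\frac{e^{(1-s)v}}v\,dv=\log\zeta(s)-\int_0^\infty\frac{T^{1-s-u}}{s-1+u}\,du .$$
The last expression continues analytically to $\sigma>1/2$, $t>0$, and equals $\log\zeta(s)+O(T^{-1/2})$ when $t\ge T/2$. Thus \eqref{mono} yields
$$2\log|\zeta(s)|\le2\Re D_\ell(s)+cL/\ell+O(T^{-1/2}).$$
We multiply by $k$ and exponentiate. The case $\sigma=1/2$ follows by continuity.
\QED

\subsection{Proof of Lemma 2}
For $T/2\le t\le3T$ set
$$A(y):=\sum_{n\le Ne^{-y}}\frac{b(n)}{n^{1/2+it}},\qquad\phi(y):=\kappa_\ell(y)\big(F_\ell-A(y)\big).$$
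The lemma is an immediate consequence of the two estimates
\begin{gather}
Q_t(\phi)\ge-E(\ell),\label{pos}\\
\big\langle|F_\ell|^2Q_t(\kappa_\ell)-Q_t(\phi)\big\rangle=K^-(\ell)+O\big(e^{-L^2/11}\big).\label{diag}
\end{gather}

To prove \eqref{pos}, apply Proposition 1 to $\Phi(v)=\int\phi(y+v)\overline{\phi(y)}dy$, for which we may take $V=\Var(\phi)^2$. This gives
$$Q_t(\phi)\ge\tfrac1{10}\|\phi\|_2^2-O\big(\Var(\phi)^2/T\big).$$
The variation of $A$ on $[0,\ell]$ is at most $\Sigma:=\sum_{Ne^{-\ell}<n\le N}b(n)/\sqrt n$, and $\Sigma^2\le NE(\ell)$ by the Cauchy--Schwarz inequality. Since $\int\kappa_\ell^2=c$, the infimum of $|F_\ell-A|$ on $[0,\ell]$ is at most $c^{-1/2}\|\phi\|_2$, and the supremum exceeds it by at most $\Sigma$. Hence $\Var(\phi)\ll\|\phi\|_2+\Sigma$, and
$$\Var(\phi)^2/T\ll\|\phi\|_2^2/T+E(\ell)/L^2 .$$
For large $T$ this proves \eqref{pos}.

For \eqref{diag}, observe that the terms containing $|F_\ell|^2$ cancel. The quantity being averaged is
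\begin{equation}\label{expanded}
L\int\kappa_\ell(y)^2Z(y,0)\,dy-2\Re\int e^{-v/2}\int\kappa_\ell(y+v)\kappa_\ell(y)Z(y,v)\,dy\,d\nu(v),
\end{equation}
where
$$Z(y,v):=e^{-ivt}\Big(F_\ell\overline{A(y)}+A(y+v)\overline{F_\ell}-A(y+v)\overline{A(y)}\Big).$$
Only $y\ge0$ and $v\in\mathcal X\cap[0,\ell]$ are relevant here.

We have $\int e^{-2v}v^{-1}|d\nu(v)|\ll1$. Expanding the exponential and using Lemma 1, we see that $F_\ell(s)$ satisfies the hypotheses of Proposition 2, with $\lambda(\{\log n\})=b(n)$ for $n\le N$. The hypotheses persist after multiplication by $e^{v(1/2-s)}$ with $v\in\mathcal X$, and they also hold for the Dirichlet polynomials underlying $A$.

Suppose that $v=\log q$ with $q\ge1$ an integer. Then $A(y)$ and $q^{-it}A(y+v)$ are both Dirichlet polynomials of length at most $Ne^{-y}\le N$. So Proposition 2 applies to each of the three products in $Z$ (to the second after complex conjugation). Each has the same main term, and we get
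$$\langle Z(y,\log q)\rangle=\sum_{n\le Ne^{-y}/q}\frac{b(n)b(nq)}{n\sqrt q}+O\big(T^{O(1)}e^{-L^2/10}\big).$$
If instead $v\ge L$, then $A(y+v)=0$, and Proposition 2 gives no main term for the remaining product. Since $|\nu|([0,\ell])\le T^{O(1)}$, all the errors together are $O(e^{-L^2/11})$. Inserting the main terms in \eqref{expanded}, and replacing $y$ by $y-\log q$, produces $K^-(\ell)$.
\QED

\subsection{Proof of Lemma 3}
Define positive measures $\mu_{0,\ell},\mu_{1,\ell},\mu_{2,\ell}$ on $[0,\infty)$ by
$$\mu_{0,\ell}:=\frac1{\ell^m}\sum_n\frac{b(n)^2}n\delta_{(\log n)/\ell},\qquad\mu_{1,\ell}:=\mu_{0,\ell}*g_1,$$
$$\int X\,d\mu_{2,\ell}:=\frac1{\ell^{m+1}}\sum_{q,n}\frac{\Lambda(q)b(n)b(nq)}{nq}\int_0^1\kappa(x)\kappa\Big(x-\frac{\log q}\ell\Big)X\Big(x+\frac{\log n}\ell\Big)dx .$$
With $\xi:=(\log N)/\ell$ we then have $E(\ell)=\ell^m\mu_{0,\ell}((\xi-1,\infty))$ and
\begin{equation}\label{tails}
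\frac{K^+(\ell)}{L\ell^m}=\mu_{1,\ell}\big((\xi,\infty)\big)-\frac{2\ell}L\mu_{2,\ell}\big((\xi,\infty)\big).
\end{equation}
We claim that for each fixed real $y$, the integrals $\int e^{yx}d\mu_{j,\ell}(x)$ with $j=0,1,2$ are bounded for $\ell\ge1/2$, and that as $\ell\to\infty$ they tend respectively to
\begin{equation}\label{limits}
a(k)S(y)^m,\qquad a(k)S(y)^mG_1(y),\qquad k\,a(k)S(y)^mG_2(y).
\end{equation}

Put $\beta(n):=b(n)n^{y/(2\ell)}$. This multiplicative function arises from the definition of $b$ on replacing $w(u)$ by $w(u)e^{yu/2}$. As $w$ vanishes beyond $1$, we have $0\le\beta\le d_{k'}$ with $k':=\lceil ke^{|y|/2}\rceil$. Also $\beta(n)\to d_k(n)$ for fixed $n$ as $\ell\to\infty$, and
$$\beta(p)^2=m\,w(\log p/\ell)^2p^{y/\ell}=m+O(\log p/\ell)\qquad(p\le e^\ell).$$
We factor $\sum_n\beta(n)^2/n$ as
$$\prod_{p\le e^\ell}\Big(1-\frac1p\Big)^{-m}\cdot\exp\Big(\sum_{p\le e^\ell}\frac{\beta(p)^2-m}p\Big)\cdot\prod_{p\le e^\ell}\bigg(\Big(1-\frac1p\Big)^me^{(m-\beta(p)^2)/p}\sum_{i\ge0}\frac{\beta(p^i)^2}{p^i}\bigg).$$
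The factors in the last product are $1+O(p^{-2})$, so that product is bounded and tends to $a(k)$. By Mertens' estimates the rest is $\ll\ell^m$, and is asymptotic to $\ell^mS(y)^m$. This proves the claim for $j=0$, and hence for $j=1$.

For a power $q$ of a prime $p$, with $q\le e^\ell$, multiplicativity gives
$$\sum_n\frac{b(n)b(nq)}{n^{1-y/\ell}}=\theta_q\sum_n\frac{\beta(n)^2}n,\qquad\theta_q:=q^{-y/(2\ell)}\frac{\sum_i\beta(p^i)\beta(p^iq)p^{-i}}{\sum_i\beta(p^i)^2p^{-i}} .$$
Here $\theta_q\ll d_{k'}(q)$ and $\theta_p=kw(\log p/\ell)+O(1/p)$. By Mertens' estimates again,
$$\frac1\ell\sum_{q\le e^\ell}\frac{\Lambda(q)\theta_q}q\int_0^1\kappa(x)\kappa\Big(x-\frac{\log q}\ell\Big)e^{yx}dx$$
is bounded, and tends to $k\int_0^1w(u)\int_0^1\kappa(x)\kappa(x-u)e^{yx}dx\,du=kG_2(y)$. This proves the claim for $j=2$.

By \eqref{limits} and the continuity theorem for Laplace transforms, the measure $\mu$ exists, and our three measures converge weakly to $a(k)\mu$, $a(k)\mu*g_1$ and $k\,a(k)\mu*g_2$. The last two have no atoms, and $\xi\to\tau$, so the limits in the lemma follow from \eqref{tails} and \eqref{limits}. Finally $\xi\ge L/(2\ell)$, so the uniform bound follows from Markov's inequality and the claim with $y=2B$.
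\QED

\section{The fifth and sixth moments}
To prove Theorem 2 we take $\kappa(x)=\sqrt{72}\,x(1-x)$ on $[0,1]$. Then $c=12/5$, and on $[0,1]$ direct integration gives
$$h(u)=\tfrac{12}5(1-5u^2+5u^3-u^5),\qquad w(u)=(1-u)^4\big(1+\tfrac85u+\tfrac25u^2\big),$$
$$g_2(v)=72v^3(1-v)\Big(\frac12-\frac{11v}{15}+\frac{v^2}5+\frac{v^3}5-\frac{v^4}6+\frac{v^5}{35}+\frac{v^6}{140}-\frac{v^7}{630}\Big).$$
Writing $x=1-v$, we obtain
$$r_3(v)=\tfrac4{875}v^4x\big(1075+4305x+4170x^2+3115x^3+1371x^4-831x^5-110x^6+30x^7\big).$$
This is visibly non-negative on $[0,1]$, and hence so is $r_{5/2}=\frac13g_2+\frac56r_3$. For $k\in\{5/2,3\}$ the function
$$\Psi_k(y):=m\log S(y)+\log R_k(y)$$
is therefore convex, and we have to bound
\begin{equation}\label{target}
\Gamma(m)C_\kappa(k)=\int_{-\infty}^{kc}(kc-y)^{m-1}e^{\Psi_k(y)}\,dy .
\end{equation}

Since $w(u)\le e^{-4u}e^{8u/5}=e^{-cu}$, the identity \eqref{expint} shows that $S(y)\le1/(2c-y)$ for $y<0$. So the range $y\le-2$ contributes at most
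$$\frac{(kc+2)^{m-1}}{(2c+2)^m}\int_0^1\frac{r_k(v)}v\,dv$$
to \eqref{target}. This is less than $1.651\times0.77<1.28$ for $k=3$, and less than $0.346\times0.98<0.34$ for $k=5/2$.

We divide the remaining range into intervals $[y_0,y_1]$. Suppose that $\Psi_k(y_i)\le\psi_i$ for $i=0,1$, and put $\delta:=y_1-y_0$ and $z_*:=kc-(y_0+y_1)/2$. Bounding $\Psi_k$ by a chord, and $\log(kc-y)$ by its tangent at the midpoint, we see that the interval contributes at most
\begin{equation}\label{piece}
\delta\,z_*^{m-1}e^{(\psi_0+\psi_1)/2}\,\frac{\sinh\omega}\omega,\qquad\omega:=\frac12\Big(\psi_1-\psi_0-\frac{(m-1)\delta}{z_*}\Big).
\end{equation}
The values of $\Psi_k$ come from the Taylor series
\begin{align*}
\log S(y)&=\log S(0)+\sum_{j\ge1}\frac{y^j}{j!}\int_0^1w(u)^2u^{j-1}du,\qquad\log S(0)=-1.74508\ldots,\\
R_k(y)&=\sum_{j\ge0}\frac{y^j}{j!}\int_0^1r_k(v)v^j\,dv .
\end{align*}
All the integrals here are rational numbers in $[0,1]$, so both series converge at least as fast as the exponential series. The table lists upper bounds $\psi$ for $\Psi_k(y)$, and upper bounds for \eqref{piece} on the interval ending at $y$.

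\begin{center}
\begin{tabular}{r|rr|rr}
&\multicolumn{2}{c|}{$k=3$}&\multicolumn{2}{c}{$k=5/2$}\\
$y$&$\psi$&\eqref{piece}&$\psi$&\eqref{piece}\\ \hline
$-2.0$&$-20.200$&&$-14.41$&\\
$0.0$&$-16.514$&$0.50$&$-11.52$&$0.14$\\
$1.0$&$-14.378$&$0.83$&$-9.86$&$0.18$\\
$2.0$&$-11.993$&$2.18$&$-8.01$&$0.37$\\
$3.0$&$-9.300$&$5.91$&$-5.94$&$0.69$\\
$3.5$&$-7.814$&$5.76$&$-4.80$&$0.48$\\
$4.0$&$-6.218$&$9.09$&$-3.58$&$0.54$\\
$4.5$&$-4.496$&$13.61$&$-2.28$&$0.51$\\
$5.0$&$-2.630$&$18.46$&$-0.87$&$0.35$\\
$5.5$&$-0.597$&$20.84$&$0.65$&$0.12$\\
$6.0$&$1.631$&$16.60$&$2.31$&$0.02$\\
$6.5$&$4.087$&$6.57$&&\\
$7.0$&$6.812$&$0.70$&&\\
$7.2$&$7.989$&$0.01$&&\\ \hline
total&&$101.06$&&$3.40$
\end{tabular}
\end{center}

\vspace{6pt}
Adding the range $y\le-2$, we conclude that
$$C_\kappa(3)\le\frac{102.34}{8!}<\frac{924}{9!}=22f(3),\qquad C_\kappa(5/2)\le\frac{3.74}{\Gamma(25/4)}<0.0203<3.7f(5/2),$$
where we used $\Gamma(25/4)>184.8$ and $f(5/2)=G(7/2)^2/288>0.0055$. Theorem 2 now follows from Theorem 1.
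\QED

\section{Remarks on the constant}
We first compare \eqref{const} with \eqref{hb}. The function $\kappa(x)=\sqrt2e^{-x}$ on $[0,\infty)$ is not a profile, but the definitions still make sense for it when $k<2$. One extends the integral defining $R_k$ to infinity, and adds $\int_1^\infty w(u)^2e^{yu}du/u$ to $\log S(y)$. Then
$$c=1,\qquad w(u)=e^{-u},\qquad S(y)=\frac1{2-y},\qquad R_k(y)=\frac{2(2-k)}{(2-y)^2},$$
and \eqref{const} is a beta integral, equal to $2/((2-k)\Gamma(k^2+2))$. This is Heath-Brown's constant, and at $k=1$ it is the true value $1$. The weight $e^{-u}$ corresponds to moving $\zeta$ off the critical line. Its tails decay only exponentially, which is what causes the pole at $k=2$.

Our results fall short of the Keating--Snaith conjecture, and the gap widens quickly with $k$. The parabola in \S5 was chosen for ease of calculation and has not been optimised, but we do not expect any profile to give the constant $42$. To see how the bound behaves for large $k$, take $\kappa=\sqrt2$ on $[0,1]$. Then $c=2$, $w(u)=(1-u)^2\le e^{-2u}$ and
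$$r_k(v)=\tfrac23\big(1-(1-v)^3\big)\big(2-k(1-v)\big)\le\tfrac43\big(1-(1-v)^3\big)\le4v .$$
Thus $R_k(y)\le e^y$ for $y\ge0$, while $S(y)\le1/(4-y)$ for $y<0$. Splitting \eqref{const} at $z=2k$ gives, for every $k\ge2$,
$$C_\kappa(k)\le\frac{e^{2k}\big(2kS(2k)\big)^{k^2}+2k(k/2)^{k^2}}{\Gamma(k^2+1)},\qquad\log S(y)=\gamma_0-\frac{25}{12}+\sum_{j\ge1}\frac{24y^j}{j\,(j+4)!} .$$
This is $\exp(O(e^{2k}/k^3))$, which is still doubly exponential. The method is designed for moderate $k$, and we do not claim that this rate of growth is the best obtainable.

Finally, \eqref{tau0} shows where the loss occurs. Its first term is the mean of the majorant in the random model. On taking $\tau_0=k/c$ that term equals $e^{-k^2\log k+O(k^2)}$, which is the bound that Harper reached heuristically in \cite[\S6]{Harper}. The integral in \eqref{tau0} is the price of evaluating mean values only for Dirichlet polynomials shorter than $T$.

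\end{document}
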